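\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BN}{\mathrm{BN}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spg}{\mathrm{Sp}^{\mathrm{gr}}}
\newcommand{\Spb}{\overline{\mathrm{Sp}}}
\newcommand{\br}[1]{[\![#1]\!]}
\DeclareMathOperator{\Map}{Map}
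\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Homotopy Coherent Functoriality For The Khovanov Homotopy Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Khovanov homotopy type extends, up to units of the sphere spectrum, to a functor on the $\infty$-category of oriented links in $\R^3$ and embedded cobordisms. Up to those units, this answers a question of Lipshitz and Sarkar. The same argument makes the integral $\mathfrak{gl}_N$ Khovanov-Rozansky complex a functor on this $\infty$-category with no ambiguity. As applications, we find a loop of tori that the homotopy type detects and the complex does not, and we show that the colored homotopy types vary coherently in families of framed links.
\end{abstract}

\section{Introduction}

Khovanov homology \cite{Kho} assigns bigraded groups to a link $L$. Lipshitz and Sarkar \cite{LS} realized these groups as the cohomology of a graded spectrum $\X(L)=\bigvee_j\X^j(L)$, the Khovanov homotopy type. Willis \cite{Wil} and Lobb, Orson and Sch\"utz \cite{LOS} extended it to colored links by taking a homotopy colimit over longer and longer twists in a cable. In each case one starts from a diagram and proves afterwards that the stable homotopy type does not depend on it. This is not enough for any construction that ranges over a \emph{space} of links or cobordisms. Such a construction needs maps, homotopies between the maps, and so on in every dimension.

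The first layer of this structure is known. An isotopy class of cobordisms induces a map on Khovanov homology, well defined up to sign \cite{Jac,Kho2,BN}. Lawson, Lipshitz and Sarkar \cite{LLS3} proved the same for $\X(L)$. These results see only the path components of the space of cobordisms. In their ICM address \cite{LS2}, Lipshitz and Sarkar asked whether $\X$ extends to a functor on the whole $\infty$-category $\LL$ of links and embedded cobordisms.

Let $\Spg$ be the $\infty$-category of $\Z$-graded spectra, and let $q$ be its grading shift. The group $U=GL_1(\Sph)$ of units of the sphere spectrum acts on every mapping space, and $\pi_0U=\{\pm1\}$. Let $\Spb$ have the same objects as $\Spg$, with mapping spaces
\[\Map_{\Spb}(X,Y)=\coprod_{j\in\Z}\Map(q^jX,Y)_{hU}.\]
A morphism in the homotopy category of $\Spb$ is thus a homogeneous map, up to homotopy and sign. We prove the following two theorems.

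\begin{theorem}
\label{main}
There is a functor of $\infty$-categories $\XX:\LL\to\Spb$ which takes an oriented link $L\subset\R^3$ to $\X(L)$. It takes a cobordism $W$ to a map of $q$-degree $-\chi(W)$, and on cohomology this map is, up to sign, Khovanov's map for $W$ read backwards.
\end{theorem}

\begin{theorem}
\label{glN}
For each $N\geq2$, the integral $\mathfrak{gl}_N$ Khovanov-Rozansky complex extends to a functor from $\LL$ to the $\infty$-category of graded chain complexes and homogeneous maps. On homotopy categories it is the functor of \cite{ETW}.
\end{theorem}

Both functors are canonical: among lifts of the known cobordism maps that are compatible with cutting links into tangles, the space of choices is contractible (Theorem \ref{lifting}). The lack of a coherent chain level theory is one of the obstacles to a derived version of the skein lasagna modules of \cite{MWW}; see the discussion in \cite{HRW}.

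The higher structure in Theorem \ref{main} is not trivial. A closed surface is an endomorphism of the empty link, so a family of closed surfaces gives a map to $(\Omega^\infty\Sph)_{hU}$.

\begin{theorem}
\label{torus}
The functor $\XX$ assigns to every loop of unknotted oriented tori in $\R^4$, based at a standard torus in $\R^3$, an element of $\pi_1\Sph=\Z/2$. The loop that turns this torus over is assigned the Hopf element $\eta$. In particular, $\XX$ does not factor through the homotopy category of $\LL$.
\end{theorem}

The colimits of \cite{Wil,LOS} can now be formed in families.

\begin{theorem}
\label{colored}
Fix colors for the components of an $\ell$-component link. There is a map from the space of embeddings of $\ell$ solid tori in $\R^3$ to the space of objects of $\Spb$ which takes each framed link to its colored Khovanov homotopy type.
\end{theorem}

\begin{remark}
\label{limits}
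Theorem \ref{main} is the coherent form of functoriality up to sign. Equivalently, $\X$ is a functor to graded spectra and homogeneous maps on an extension of $\LL$, whose mapping spaces are principal $U$-bundles over the spaces of cobordisms. We do not determine whether this extension splits. We also do not treat links in $S^3$, which lasagna modules require.
\end{remark}

The starting point is an idea of Khovanov \cite{Kho2} and Bar-Natan \cite{BN}, which is also used in \cite{LLS3}: between sufficiently simple tangles there is essentially only one map of the right degree, so movie moves hold automatically. We do not list higher movie moves. Instead we cut every cobordism into small bricks for which the relevant space of maps is contractible. We then show, by a covering argument, that the choice of bricks does not matter in families of any dimension. The closest earlier result on higher coherence that we know of is that of Liu, Mazel-Gee, Reutter, Stroppel and Wedrich \cite{LMRSW}. They construct a braided monoidal $(\infty,2)$-category from complexes of Soergel bimodules. It applies to braids, and its coefficients are chain complexes.

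Section 2 fixes our models and conventions. Section 3 proves a lifting theorem which makes no reference to Khovanov homology. Section 4 constructs the categories of spectra to which we apply it, and proves Theorem \ref{main}. Section 5 contains the proofs of Theorems \ref{glN}, \ref{torus} and \ref{colored}. One formal lemma is proved in the Appendix.

\section{Background}

\subsection{The $\infty$-Category of Links}

We use coordinates $(t,x,y,z)$ on $\R^4$, where $t$ is time and diagrams are drawn in the $(x,y)$-plane. Let $\Psi$ be the space of smooth oriented surfaces $W\subset\R\times(-1,1)^3$ that are closed subsets of $\R^4$. It has the topology of smooth convergence on compact sets; see \cite{GRW}. We write $W_s$ for the part of $W$ at time $s$, and call $s$ \emph{regular} if it is a regular value of $t|_W$.

\begin{definition}
A \emph{cut set} is a finite subset $C\subset(-1,1)$. It is \emph{valid} for $W$ over $[a,b]$ if the following holds for each $(s,c)\in[a,b]\times C$: the points of $W$ lying over $(s,c)$ are regular points of $(t,x):W\to\R^2$, and they have distinct $y$-coordinates. We allow $a=b$. Let $\PP$ be the category of cut sets, with one arrow $C\to C'$ whenever $C'\subseteq C$.
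\end{definition}

Validity is an open condition. Let $\LL_C$ be the simplicial space whose $p$-simplices are the tuples $(W;t_0\leq\dots\leq t_p)$ with each $t_i$ regular and $C$ valid over $[t_0,t_p]$. This is the usual Segal space model of a cobordism category, and we use the same symbol for the $\infty$-category that it presents. The part of $W$ outside $[t_0,t_p]$ can be pushed off to infinity. Thus the objects of $\LL:=\LL_\emptyset$ are oriented links, and its mapping spaces are the spaces of oriented cobordisms in $[0,1]\times\R^3$. The inclusions $\LL_C\subseteq\LL_{C'}$ make $C\mapsto\LL_C$ a functor on $\PP$.

The planes $x=c$, for $c\in C$, divide an object of $\LL_C$ into tangles, which we call its \emph{pieces}. They divide a morphism into tangle cobordisms, which we call its \emph{bricks}.

Write $\Psi(t_\bullet,C)\subset\Psi$ for the open set of those $W$ for which $(W;t_\bullet)$ is a simplex of $\LL_C$. If $t_0<\dots<t_p$, rescaling time shows that the inclusion of $\Psi(t_\bullet,C)$ in the space of all $p$-simplices is a weak equivalence. It will be convenient to make time discrete. Let $\LL_C^\delta$ be the simplicial space whose space of $p$-simplices is $\coprod_{t_0\leq\dots\leq t_p}\Psi(t_\bullet,C)$.

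\begin{lemma}
\label{time}
The map $\LL_C^\delta\to\LL_C$ is a localization of $\infty$-categories.
\end{lemma}

The proof is in the Appendix.

\subsection{Khovanov's Complex With Cuts}

Let $A=\Z[v_-]/(v_-^2)$ be Khovanov's Frobenius algebra, with unit $v_+$. The cellular \emph{chain} complex of $\X(L)$ is the Khovanov complex of the mirror of $L$, with both gradings negated. We write $\br{L}$ for this complex, and use the same convention for tangles. So $v_+$ has $q$-degree $-1$, $v_-$ has $q$-degree $1$, and a link cobordism has $q$-degree $-\chi$.

Let $C$ be a cut set. Let $a$ and $b$ be closed $1$-manifolds in the square $(-1,1)^2$, transverse to the lines $x=c$ for $c\in C$, and meeting each such line in the same number of points. The planes $x=c$ divide $[0,1]\times[-1,1]^2$ into boxes. Draw $a$ on the bottoms of these boxes and $b$ on their tops, and join the endpoints in order along the walls. This gives a collection of circles $a\cup_Cb$ on the boundary spheres of the boxes. A \emph{labeling} assigns $v_+$ or $v_-$ to each circle.

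Let $\BN_C$ be the additive category generated by $q$-shifts of such curves, in which $\Hom(a,b)$ has the labelings of $a\cup_Cb$ as a basis. The grading is shifted so that identities have degree zero. If the numbers of points differ there are no morphisms. In other words, we take a tensor product of Bar-Natan's dotted cobordism categories, one for each strip. Gluing strips gives functors $\BN_C\to\BN_{C'}$ for $C'\subseteq C$.

Let $\HH_C$ be the category of bounded complexes over $\BN_C$ in which a morphism is an integer $j$ together with a chain map of $q$-degree $j$, taken up to homotopy and sign.

\begin{theorem}[Bar-Natan \cite{BN}; see also \cite{Kho2}]
\label{BN theorem}
The complex of a tangle, and the map induced by a tangle cobordism, define a functor up to homotopy and sign which is compatible with planar gluing. Hence the tensor product over the pieces defines functors $\Phi_C:\LL_C\to\HH_C$, natural in $C$.
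\end{theorem}

Strictly, $\Phi_C$ is defined on links with a generic projection. These form full subcategories equivalent to the $\LL_C$, compatibly with $C$. Validity keeps the endpoints of the pieces in order, so they can be straightened canonically.

We will use one standard consequence. Let $\Sigma$ be a cobordism between tangles $T_0$ and $T_1$, and let $\partial\Sigma$ be the link obtained by gluing $T_1$ to the reflection of $T_0$. Up to a shift in $q$-degree,
\begin{equation}
\label{duality}
\Hom(\br{T_0},\br{T_1})\simeq\br{\partial\Sigma},
\end{equation}
and the map induced by $\Sigma$ corresponds, up to sign, to the class of $\Sigma$ viewed as a cobordism from the empty link. The equivalence bends the incoming end around. Its inverse bends that end back, and the two composites are isotopic to identities.

\subsection{Categories Up To Units}

Let $\MM$ be a stable $\infty$-category with an autoequivalence $q$. Since $\MM$ is a module over finite spectra, the group $G=\Z\times BU$ acts on it, with $\Z$ acting through $q$. We write $\overline{\MM}=\MM_{hG}$ for the homotopy orbits. Its mapping spaces are $\coprod_j\Map(q^jX,Y)_{hU}$. The construction is natural for exact functors that commute with $q$. Applied to $\Spg$, it gives the category $\Spb$ of the introduction.

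\section{A Lifting Theorem For Link Cobordisms}

\subsection{Trivial Bricks and the Statement}

\begin{definition}
A brick $W\cap([a,b]\times[c,c']\times[-1,1]^2)$ is \emph{trivial} if it is a union of disks whose boundary is an unlink in the boundary of this $4$-dimensional box. A piece is \emph{trivial} if the product cobordism on it is a trivial brick.
\end{definition}

In the next theorem, $\HH$ and $\Phi$ are arbitrary.

\begin{theorem}
\label{lifting}
Let $C\mapsto\EE_C$ and $C\mapsto\HH_C$ be functors from $\PP$ to $\infty$-categories. Let $\pi_C:\EE_C\to\HH_C$ and $\Phi_C:\LL_C\to\HH_C$ be natural transformations with the following properties.
\begin{enumerate}[I.]
\item Each $\pi_C$ is conservative, and each object $\Phi_C(L)$ has a lift to $\EE_C$.
\item Let $W$ be a morphism of $\LL_C$ whose bricks are all trivial. For any lifts of the source and target of $\Phi_C(W)$, the space of lifts of $\Phi_C(W)$ with that source and target is contractible.
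\end{enumerate}
Then the space of natural transformations $\LL_C\to\EE_C$ lifting $\Phi$ is contractible.
\end{theorem}

Applying (II) to a product cobordism and using (I) gives a third property.
\begin{enumerate}[I.]
\setcounter{enumi}{2}
\item If all pieces of $L$ are trivial, the space of lifts of the object $\Phi_C(L)$ is contractible.
\end{enumerate}

The ends of a trivial brick need not be trivial pieces, as the birth of a circle shows. We will therefore cut links more finely than the cobordisms between them.

\subsection{Tame Cobordisms}

Fix a bounded open interval $J$. All times in this subsection lie in $J$.

At a point of $W$, consider the vector in $\R^2$ formed by the Jacobians of $(t,x)$ and $(t,y)$ in local coordinates. Where $t$ is regular, this vector is a nonzero multiple of the projection of a tangent vector of the level set. A \emph{double point} is a pair of distinct points of $W$ with the same $(t,x,y)$. It is \emph{degenerate} if the two vectors are linearly dependent.

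\begin{definition}
We call $W$ \emph{tame} if the following hold at all times in $J$.
\begin{enumerate}[(a)]
\item Every critical point of $t|_W$ has finite Milnor number.
\item Each fiber of $(t,x):W\to\R^2$ contains only finitely many critical points of this map.
\item At each time, degenerate double points occur at only finitely many values of $x$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{generic}
Every map $D^k\to\Psi$ can be changed by an arbitrarily small homotopy so that all of its values are tame.
\end{lemma}
\begin{proof}
First make the family smooth over a compact interval of times containing $J$, as in \cite[Section 2]{GRW}. We then apply the jet and multijet transversality theorems, with parameters, to the coordinate functions on its total space.

Function germs of infinite Milnor number have infinite codimension \cite{Tou}. That is, for some $l$ there is an algebraic set of $l$-jets, of codimension greater than $k+2$, containing the jets of all such germs. A generic family misses this set, which gives (a).

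For (b), the $m$-tuples of points on one member of the family form a manifold of dimension $2m+k$. Requiring them to lie in one fiber and to be critical imposes $2(m-1)+m$ conditions. So this does not happen in a generic family once $m>k+2$.

For (c), consider $m$ disjoint pairs of points, which vary in a manifold of dimension $4m+k$. Each degenerate double point imposes four conditions, and lying at a common time imposes $m-1$ more. So this does not happen once $m>k+1$. Double points with different values of $x$ are disjoint pairs, and (c) follows.
\end{proof}

A germ of finite Milnor number has an isolated critical point and is a polynomial in suitable coordinates. So if $W$ is tame, the critical points of $t$ are isolated and every $W_s$ is a finite graph, smooth away from those points.

The next lemma is the geometric core of the argument.

\begin{lemma}
\label{local}
Let $W$ be tame, and let $C$ be valid at the time $s$. There are a cut set $C'\supseteq C$ and $\epsilon>0$ such that:
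\begin{itemize}
\item $C'$ is valid over $[s-\epsilon,s+\epsilon]$;
\item for all regular times $a<b$ with $s-\epsilon\leq a\leq s\leq b\leq s+\epsilon$, the bricks of $W$ over $[a,b]$ with respect to $C'$ are trivial.
\end{itemize}
If $s$ is regular, the pieces of $W_s$ with respect to $C'$ are also trivial.
\end{lemma}
\begin{proof}
The values of $c$ that are valid at time $s$ are dense. Indeed, the invalid values come from the finitely many singular points of $W_s$, from critical values of $x$ on its smooth part, and from double points. The second set has measure zero by Sard's theorem. The third is countable, by (c) and because nondegenerate double points are isolated.

At each point of $W$, at least one of the projections $(t,x,y)$, $(t,x,z)$ and $(y,z)$ is an immersion. For if the first two are not, the tangent plane contains both $\partial_z$ and $\partial_y$. We may therefore cover $W_s$ by open subsets of $W$, which we call charts, each of which is embedded by one of these projections and contains no cycle of the graph $W_s$.

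Fix $x_0\in[-1,1]$. The fiber of $(t,x)$ over $(s,x_0)$ is compact, and it is countable by (b). Choose a square grid in the $(y,z)$-plane whose lines miss the projection of this fiber. Make the grid fine enough that the part of the fiber in each square lies in one chart. By compactness there is a neighborhood $O$ of $(s,x_0)$ such that the part of $W$ over $O$ also misses the grid lines, and its part in each square also lies in one chart.

Finitely many such neighborhoods cover $\{s\}\times[-1,1]$. Choose $C'\supseteq C$ valid at $s$, and then $\epsilon$, so that each rectangle $[s-\epsilon,s+\epsilon]\times[c,c']$ between consecutive points of $C'\cup\{\pm1\}$ lies in one of them. Decrease $\epsilon$ until $C'$ is valid over $[s-\epsilon,s+\epsilon]$ and every time in this interval, except possibly $s$, is regular.

Let $\Sigma$ be the brick over $R=[a,b]\times[c,c']$. The function $t$ has no critical points on the side boundary of $\Sigma$, and no critical values other than $s$. So shrinking $[a,b]$ towards $s$ gives a nested family of homotopy equivalent compact surfaces, with intersection $\Sigma\cap W_s$. Each component of this intersection lies in a chart, so it is a tree. By continuity of \v{C}ech cohomology, each component of $\Sigma$ is acyclic, and hence a disk.

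The link $\partial\Sigma$ lies in the solid tori $\partial R\times\Delta$, where $\Delta$ runs over the squares of the grid, slightly shrunk. These are neighborhoods of the components of an unlink, so it suffices to treat one square. Suppose that its chart is embedded by $(t,x,y)$. Sliding in the $z$-direction moves the link into an annulus $\partial R\times[-1,1]\times\{z_0\}$. This annulus lies in a sphere, so the link is an unlink. The case of $(t,x,z)$ is the same.

Suppose instead that the chart is embedded by $(y,z)$. Then the disks project to disjoint disks $\Omega_i$ in the $(y,z)$-plane. The $i$th boundary circle lies on the boundary of the unknotted solid torus $\partial R\times\Omega_i$ and winds once in the direction of $\partial\Omega_i$. It is therefore unknotted. These solid tori are again neighborhoods of the components of an unlink, so the link is an unlink.

Finally, if $s$ is regular, the bricks over $[s,s+\epsilon]$ are isotopic to the product cobordisms on the pieces of $W_s$.
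\end{proof}

\begin{definition}
A \emph{decomposition} $D$ consists of times $s_0<\dots<s_k$, cut sets $C_0,\dots,C_k$, and cut sets $B_i\subseteq C_{i-1}\cap C_i$ for $1\leq i\leq k$. It is \emph{good} for $W$ if:
\begin{itemize}
\item each $s_i$ is regular, and $C_i$ is valid at $s_i$ with trivial pieces;
\item each $B_i$ is valid over $[s_{i-1},s_i]$ with trivial bricks.
\end{itemize}
We write $\Psi^D\subset\Psi$ for the open set of those $W$ for which $D$ is good.
\end{definition}

For a cut set $C$, let $T_D(C)$ be the poset generated by the following directed graph. It has a vertex $s_i$ whenever $C\subseteq C_i$, and an edge $s_{i-1}\to s_i$ whenever $C\subseteq B_i$. Then $T_D$ is a functor on $\PP$. We say that $D'$ \emph{refines} $D$, and write $D\leq D'$, if for every $C$ the elements and relations of $T_D(C)$ are among those of $T_{D'}(C)$.

\begin{lemma}
\label{refine}
Let $W$ be tame. Suppose we are given finitely many regular times and finitely many pairs $(C,[a,b])$, where $a$ and $b$ are among the given times and $C$ is valid over $[a,b]$. Then there is a decomposition $D$, good for $W$, whose times include the given ones and such that $a\leq b$ in $T_D(C)$ for each given pair. In particular, any two decompositions that are good for $W$ have a common refinement that is good for $W$.
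\end{lemma}
\begin{proof}
Let $I$ be the smallest interval containing the given times. For $s\in I$, let $C(s)$ be the union of the given cut sets whose intervals contain $s$. Apply Lemma \ref{local} to $C(s)$, obtaining $B(s)$ and $\epsilon(s)$.

We can partition $I$ by regular times $s_0<\dots<s_k$, including the given ones, so that each $[s_{i-1},s_i]$ contains a point $u_i$ and lies within $\epsilon(u_i)$ of it. To do so, first set aside a small interval around each of the finitely many non-regular times. On what remains every time is regular, and repeated bisection gives the partition, by compactness.

Put $B_i=B(u_i)$. Obtain $C_i$ by applying Lemma \ref{local} at the time $s_i$ to $B_i\cup B_{i+1}\cup C(s_i)$, omitting undefined terms. The resulting decomposition is good. If $[s_{i-1},s_i]\subseteq[a,b]$ for a given pair $(C,[a,b])$, then $u_i\in[a,b]$ and so $C\subseteq B_i$, as required.

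For the last statement, use the times of both decompositions, with all of their pairs $(C_i,[s_i,s_i])$ and $(B_i,[s_{i-1},s_i])$.
\end{proof}

\subsection{Proving Theorem \ref{lifting}}

Let $\DD$ be the poset of all decompositions, with no restriction on their times. For a nonempty finite chain $\sigma$ in $\DD$, put
\[\Psi^\sigma=\bigcap_{D\in\sigma}\Psi^D,\qquad T_\sigma=T_{\min\sigma}.\]
If $\sigma\supseteq\sigma'$, then $\Psi^\sigma\subseteq\Psi^{\sigma'}$ and $T_\sigma\subseteq T_{\sigma'}$. A surface in $\Psi^\sigma$, together with a chain in $T_\sigma(C)$, is a simplex of $\LL_C^\delta$. Identifying posets with their nerves, we obtain a map of simplicial spaces
\begin{equation}
\label{colimit}
\hocolim_\sigma\ \Psi^\sigma\times T_\sigma(C)\longrightarrow\LL_C^\delta,
\end{equation}
which is natural in $C$.

\begin{lemma}
\label{cover}
The map (\ref{colimit}) is a weak equivalence in each simplicial degree.
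\end{lemma}
\begin{proof}
We use the following form of the Seifert-van Kampen theorem \cite[Theorem A.3.1]{Lur}. Let $\sigma\mapsto V_\sigma$ be a functor from a small category to the open subsets of a space $K$. Suppose that for every point of $K$, the full subcategory of those $\sigma$ for which $V_\sigma$ contains the point is weakly contractible. Then $\hocolim V_\sigma\to K$ is a weak equivalence.

Fix $t_0\leq\dots\leq t_p$. Let $\DD'\subset\DD$ consist of those $D$ for which $t_\bullet$ is a chain in $T_D(C)$. This subset is closed under refinement. So we must show that
\[\hocolim_{\sigma\subset\DD'}\Psi^\sigma\longrightarrow\Psi(t_\bullet,C)\]
is a weak equivalence. Take a map $g:D^k\to\Psi(t_\bullet,C)$ with a lift over $\partial D^k$. By simplicial approximation, we may assume that the lift comes from a triangulation of $\partial D^k$ and a simplicial map to the nerve of $\DD'$, such that $g$ carries each closed simplex into $\Psi^\sigma$ for the corresponding chain $\sigma$.

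These are finitely many open conditions on $g$. Choose $J$ to contain all of the times that they involve, together with $t_0,\dots,t_p$. By Lemma \ref{generic} we may assume that every value of $g$ is tame.

Now restrict to decompositions in $\DD'$ whose times lie in $J$. By Lemma \ref{refine}, those that are good for a given value of $g$ form a nonempty directed poset. The category of chains in this poset is its barycentric subdivision, and so is weakly contractible. Hence $\hocolim_\sigma g^{-1}(\Psi^\sigma)\to D^k$ is a weak equivalence. The lift over $\partial D^k$ factors through this homotopy colimit, so it extends over $D^k$ up to homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
Let $W\in\Psi^D$. We first show that the composite $T_D(C)\to\LL_C\to\HH_C$ determined by $W$ has a contractible space of natural lifts.

For a cut set $B$, let $h_B=\Hom_\PP(B,-)$. For an $\infty$-category $K$, a natural transformation $h_B\times K\to\EE$ is the same as a functor $K\to\EE_B$. Each $T_D(C)$ is a disjoint union of finite linear orders, and so is free as an $\infty$-category on the graph that defines it. Consequently $T_D$ is the homotopy pushout obtained from $\coprod_ih_{C_i}$ by attaching $h_{B_i}\times[1]$ along its two ends, for $1\leq i\leq k$.

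A natural lift on $T_D$ therefore consists of the following data:
\begin{itemize}
\item a lift of each object $\Phi_{C_i}(W_{s_i})$ to $\EE_{C_i}$;
\item a lift to $\EE_{B_i}$ of the morphism given by $W$ over $[s_{i-1},s_i]$, whose source and target are the images of the objects just chosen.
\end{itemize}
The first choices form a contractible space by (III), and the second do so by (II). This proves the claim.

The natural lifts on $\Psi^\sigma\times T_\sigma$ are thus the sections of a fibration over $\Psi^\sigma$ with contractible fibers, so they form a contractible space. By Lemma \ref{cover}, the space of natural lifts on $\LL^\delta_C$ is the homotopy limit of these spaces over $\sigma$. Hence it is contractible too.

Finally, $\pi_C$ is conservative. So every lift on $\LL_C^\delta$ inverts the morphisms that become invertible in $\LL_C$. By Lemma \ref{time}, natural lifts on $\LL_C^\delta$ are the same as natural lifts on $\LL_C$.
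\end{proof}

\begin{remark}
\label{flat remark}
Call a cobordism \emph{flat} if it lies in the hyperplane $z=0$. Theorem \ref{lifting} holds, with the same proof, for the categories of flat cobordisms. The perturbations needed for (a) and (b) in Lemma \ref{generic} involve only $t$ and $x$, and a flat cobordism has no double points.
\end{remark}

\section{Lifting the Khovanov Complex to Spectra}

To apply Theorem \ref{lifting} we need a version of $\BN_C$ over the sphere spectrum which is natural in $C$. We obtain it by replacing each structure constant with a finite set. The rule is that of Hu, Kriz and Kriz \cite{HKK} and Lawson, Lipshitz and Sarkar \cite{LLS2}, restated for surfaces in punctured balls. Related spectral categories of tangles appear in \cite{LLS3,SW}.

\subsection{Decorated Surfaces}

Let $Y\subset\R^3$ be a disjoint union of balls with the interiors of finitely many smaller balls removed. The boundaries of the removed balls are the \emph{inputs}, and the outer spheres are the \emph{outputs}. Let $\Sigma\subset Y$ be a compact, properly embedded surface.

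We view a label on a circle in any such sphere as a coorientation of the circle in $\Sigma$. The label $v_-$ points out of the ball bounded by the sphere, and $v_+$ points into it. A boundary circle is a \emph{source} if its coorientation points into $\Sigma$. So the sources are the inputs labeled $v_-$ and the outputs labeled $v_+$. For connected $\Sigma$ of genus $g$, the corresponding matrix entry of Khovanov's TQFT is $2^g$ if
\begin{equation}
\label{one source}
g+\#\{\text{sources}\}=1,
\end{equation}
and it is zero otherwise.

Suppose that $\Sigma$ is connected of genus one. Capping its boundary with disjoint disks outside $Y$ gives a torus in $S^3$, and each side of this torus has first homology $\Z$. A \emph{spin} on $\Sigma$ is a choice of generator for each side such that the two have linking number $+1$. There are exactly two spins. The two homology groups are the quotients of $H_1(\Sigma)/H_1(\partial\Sigma)$ by the left and right kernels of the Seifert form. So spins can be described using this form alone.

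\begin{definition}
A \emph{decoration} of $\Sigma$ is a labeling of $\partial\Sigma$ satisfying (\ref{one source}) on every component, together with a spin on every component of genus one.
\end{definition}

The number of decorations with a given boundary labeling is the corresponding matrix entry of the TQFT. In a family of surfaces, the decorations form a finite covering space.

\begin{lemma}
\label{cutting}
Cut $Y$ along disjoint spheres in its interior that are transverse to $\Sigma$. There is a canonical bijection between decorations of $\Sigma$ and decorations of the parts that agree on the new circles. It is continuous in families, and cutting in two stages gives the same bijection as cutting at once.
\end{lemma}
\begin{proof}
We may assume that $\Sigma$ is connected. Fix a decoration, and let $\gamma$ be a new circle.

If $\gamma$ separates $\Sigma$, coorient it away from the side that contains the source or the genus. If it does not, then $\Sigma$ has genus one. Since $\gamma$ lies on a sphere transverse to $\Sigma$, it has zero self-linking in the surface framing. It is therefore null-homologous in exactly one side of the capped torus. Intersection with $\gamma$ identifies the first homology of that side with $\Z$, and we coorient $\gamma$ so that the generator chosen by the spin is positive. Finally, a part of genus one has the same first homology modulo boundary as $\Sigma$, and the same Seifert form, so it inherits the spin.

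Conversely, consider compatible decorations of the parts. Let $\Gamma$ be the graph with a vertex for each component of a part and an edge for each new circle. Each new circle is a source on exactly one of its two sides. Summing (\ref{one source}) over the vertices therefore gives
\[b_1(\Gamma)+\sum_vg_v+\#\{\text{sources on }\partial\Sigma\}=1,\]
which is (\ref{one source}) for $\Sigma$.

If $\Gamma$ is a tree, its edges must point away from the one vertex that carries the source or the genus. Otherwise $\Gamma$ has one cycle. The cycle must be oriented coherently, and all other edges must point away from it. The circles on the cycle are parallel non-separating curves on the torus, so the two coherent orientations correspond to the two spins under the rule above. This proves that we have a bijection.

The rule depends only on the topology, so it is continuous. For the last statement, there are two cases to check. If $\gamma$ is non-separating in a part, its coorientation is the same in both procedures because the Seifert forms agree. If $\gamma$ separates a part, both procedures coorient it away from the source or genus of that part, since both give a decoration of the finer parts.
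\end{proof}

\subsection{The Categories $\MM_C$}

Let $C_1,\dots,C_p$ be cut sets containing $C$, and let $a_0,\dots,a_p$ be curves for which all of the $a_{i-1}\cup_{C_i}a_i$ are defined. Stack the boxes for the $a_{i-1}\cup_{C_i}a_i$ in $p$ layers inside the boxes for $a_0\cup_Ca_p$, and shrink them slightly. Fill the gaps with the product surfaces on the $a_i$ between the layers, and with vertical strips across the walls. We obtain a surface with inputs $a_{i-1}\cup_{C_i}a_i$ and output $a_0\cup_Ca_p$.

Under the TQFT, the cases $p=0$, $1$ and $2$ give the identities, the gluing functors and the composition of the categories $\BN_C$. The space of choices in this picture is contractible, and inserting such pictures into the inputs of another gives a picture of the same kind.

Define a $(2,1)$-category $\Aa_C$ as follows. Its objects are finite formal sums of $q$-shifted curves. A morphism from $a$ to $b$ is a finite set with a map to the set of labelings of $a\cup_Cb$ of degree zero, and morphisms between sums are matrices of these. The $2$-morphisms are bijections over the labelings. To compose two morphisms, take the set of triples consisting of an element of each and a decoration of the picture for $p=2$ with the corresponding input labels. Identities and the functors $\Aa_C\to\Aa_{C'}$ are defined in the same way from $p=0$ and $p=1$.

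By Lemma \ref{cutting}, every iterated composite of these operations is canonically identified with the one defined by a single picture. This provides the associativity, unit and functoriality isomorphisms. The last statement of that lemma shows that all diagrams of these isomorphisms commute. So $C\mapsto\Aa_C$ is a functor on $\PP$, and taking cardinalities gives natural functors $\Aa_C\to\BN_C$.

A flat cobordism, oriented or not, for which $C$ is valid gives a surface with no inputs in the boxes for $C$. Its set of decorations is a morphism of $\Aa_C$, after a $q$-shift. By Lemma \ref{cutting} again, this assignment is a functor on the $\infty$-category of such cobordisms, and it is natural in $C$. We call it the \emph{flat functor}.

The category $\Aa_C$ has finite direct sums. Let $\MM_C$ be the smallest stable subcategory containing the representable functors in the $\infty$-category of product-preserving functors $\Aa_C^{op}\to\Sp$. This construction is natural in $C$. The mapping spectrum between two representables is the group completion of the groupoid of morphisms in $\Aa_C$. By the Barratt-Priddy-Quillen theorem, it is a wedge of copies of $\Sph$, one for each labeling of degree zero.

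The functor $\Aa_C\to\BN_C$ extends naturally to an exact functor $X\mapsto\Z X$ from $\MM_C$ to bounded complexes over $\BN_C$. Induction on cells shows that every mapping spectrum $\hom(X,Y)$ in $\MM_C$ is finite, and that
\begin{equation}
\label{chains}
H\Z\wedge\hom(X,Y)\simeq\Hom^0(\Z X,\Z Y),
\end{equation}
where the right side is the complex of maps of $q$-degree zero.

\subsection{Proving Theorem \ref{main}}

\begin{lemma}
\label{rigid}
Let $W:L_0\to L_1$ be a morphism of $\LL_C$ with trivial bricks. In the $q$-degree of $\Phi_C(W)$, the homology of $\Hom(\Phi_CL_0,\Phi_CL_1)$ is a single $\Z$ in homological degree zero, and $\Phi_C(W)$ generates it.
\end{lemma}
\begin{proof}
The Hom complex is the tensor product of the Hom complexes of the bricks. Consider a brick $\Sigma$ consisting of $k$ disks. By (\ref{duality}), its complex is equivalent to $A^{\otimes k}$, placed in homological degree zero. The class of $\Sigma$ has $q$-degree $-k$, which is the lowest that occurs. So it equals $m\,v_+^{\otimes k}$ for some integer $m$. It suffices to show that $m=\pm1$.

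Deform $A$ to $\Z[h,v_-]/(v_-^2-hv_-)$, with $h$ in degree $2$. The lowest degree is unchanged, so the class of $\Sigma$ is still $m\,v_+^{\otimes k}$. Now set $h=1$ and reduce modulo a prime $p$. In the resulting theory, a cobordism with no closed components takes a canonical generator to a combination, with nonzero coefficients, of the canonical generators given by its compatible orientations (\cite[Section 4]{Ras}, and \cite{MTV} over an arbitrary field). So the class of $\Sigma$ is nonzero, and $p$ does not divide $m$. This holds for every $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{lifting} to the functors $\Phi_C$ of Theorem \ref{BN theorem}. We take $\EE_C=\overline{\MM_C}$, and let $\pi_C$ be induced by $X\mapsto\Z X$.

Suppose that $\Z X\simeq0$. By (\ref{chains}), $\hom(X,X)$ is a finite spectrum with no homology, and so $X\simeq0$. Applying this to cones shows that $\pi_C$ is conservative.

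Given an object $L$ of $\LL_C$, we may assume that its projection is a diagram. The saddles in its cube of resolutions are flat cobordisms with disjoint supports, so the flat functor turns this cube into a cube in $\Aa_C$. Its total cofiber in $\MM_C$, with the usual suspension and $q$-shift, is a lift of $\Phi_C(L)$. This proves (I).

For (II), let $W$ have trivial bricks, and let $X_0$ and $X_1$ be any lifts of its ends. By Lemma \ref{rigid} and (\ref{chains}), the mapping spectrum from $X_0$ to $X_1$ in the $q$-degree of $\Phi_C(W)$ is a finite spectrum with the homology of $\Sph$. It is therefore equivalent to $\Sph$. The maps lying over $\pm\Phi_C(W)$ form the two components of $\Omega^\infty\Sph$ of degree $\pm1$, which together are a free $U$-orbit. The space of lifts of $\Phi_C(W)$ is thus $U_{hU}\simeq *$.

Theorem \ref{lifting} now gives natural lifts $\LL_C\to\overline{\MM_C}$. Mapping out of the $q$-shifts of the empty curve defines an exact functor $\MM_\emptyset\to\Spg$. We define $\XX$ to be the composite
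\[\LL\longrightarrow\overline{\MM_\emptyset}\longrightarrow\Spb.\]
It lifts $\Phi_\emptyset$, so it has the stated degrees and the stated effect on cohomology.

It remains to identify $\XX(L)$. Choose a diagram of $L$, and a cut set $C$ with at most one crossing or one turning point in each strip. The pieces are trivial, so by (III) the value of the lift at $L$ in $\overline{\MM_C}$ is the total cofiber described above. By naturality in $C$, the spectrum $\XX(L)$ is the total cofiber of the cube of resolutions in $\Aa_\emptyset$, evaluated on the empty curve.

This is a cube in the Burnside category. Its vertices are the sets of Khovanov generators, and its edges are given by the Khovanov differential. The bijection on a two-dimensional face is forced unless the face is a ladybug configuration. On those faces it is one of the two ladybug matchings, and it is always the same one because Lemma \ref{cutting} is invariant under isotopy. By \cite{LLS1}, the total cofiber of this cube is the spectrum constructed in \cite{LS} from that matching. It is shown in \cite{LS} that the two matchings give equivalent spectra. Hence $\XX(L)\simeq\X(L)$.
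\end{proof}

\section{Applications}

\subsection{Khovanov-Rozansky Complexes}

We use the theorem of Ehrig, Tubbenhauer and Wedrich \cite{ETW}, in the integral form used in \cite[Section 2]{MWW}. It assigns to each oriented tangle diagram a bounded complex of $\mathfrak{gl}_N$ webs and foams, and to each isotopy class of cobordisms a homotopy class of homogeneous chain maps. The assignment is a functor, with no sign ambiguity, and it is compatible with planar gluing. We color all strands by $1$ and use the normalization that is independent of framing.

\begin{proof}[Proof of Theorem \ref{glN}]
Repeat the definition of $\BN_C$ with webs in place of curves and foams in place of dotted cobordisms. Let $\EE_C$ be the $\infty$-category of bounded complexes over the result, whose mapping spaces are the disjoint unions over $j$ of the spaces of maps of $q$-degree $j$. Let $\HH_C$ be its homotopy category. Gluing makes these functors of $C$, and the theorem just quoted provides $\Phi_C$.

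Property (I) is immediate. The equivalence (\ref{duality}) holds by the same bending argument. So if $W$ has trivial bricks, the Hom complex between its ends is equivalent to a tensor product of complexes of unlinks. Its homology is concentrated in homological degree zero, and therefore every component of the mapping space is contractible. The space of lifts of $\Phi_C(W)$ is one such component, which gives (II).

Apply Theorem \ref{lifting}, and compose the lift for $C=\emptyset$ with the functor of maps out of the empty web.
\end{proof}

\subsection{A Loop of Tori}

\begin{proof}[Proof of Theorem \ref{torus}]
Let $T$ be a standard torus of revolution in the hyperplane $z=0$. It has two decorations, its two spins, and its map on homology is multiplication by $\pm2$. So $\XX$ sends the space of unknotted tori to the component of $2$ in $(\Omega^\infty\Sph)_{hU}$.

The element $-1\in\pi_0U$ moves the component of $2$ in $\Omega^\infty\Sph$. The orbit map $u\mapsto2u$ induces multiplication by $2$ on $\pi_1\Sph=\Z/2$, which is zero. The long exact sequence of the quotient therefore identifies the fundamental group of our component with $\pi_1\Sph$.

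On oriented flat cobordisms we have two natural lifts of $\Phi$: the one constructed in Section 4.3, and the flat functor. By Remark \ref{flat remark} they are equivalent. So on a loop of flat tori, $\XX$ is given by the monodromy of the set of spins, followed by the map from finite sets to $\Omega^\infty\Sph$.

Rotate $T$ by the angle $\pi$, within the hyperplane, about a line through its center in its equatorial plane. This returns $T$ to itself with its orientation. It acts by $-1$ on $H_1(T)$, so it exchanges the two spins. A transposition maps to $\eta$ under the Barratt-Priddy-Quillen map.
\end{proof}

The functors of Theorem \ref{glN} send every loop of closed surfaces to zero, since the space of self-maps of the complex $\Z$ is discrete.

\subsection{Colored Links}

Given a framed link $L$ with colors $n_1,\dots,n_\ell$, let $L(k)$ be its cable with $n_i$ coherently oriented strands and $k$ right-handed full twists along the $i$th component. The skein sequence at a positive crossing gives an inclusion of the spectrum of the oriented resolution. Composing these inclusions gives maps $\X(L(k))\to\X(L(k+1))$, homogeneous in $q$. Willis \cite[Sections 3 and 4]{Wil} proves that in each normalized $q$-degree these maps are equivalences for large $k$, and defines the colored homotopy type as their homotopy colimit.

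\begin{proof}[Proof of Theorem \ref{colored}]
In the standard solid tori, fix the cables $L(k)$, and fix cobordisms $L(k)\to L(k+1)$ that add the new crossings one at a time by twisted bands. Let $E$ be the space of embeddings of the solid tori. Transporting the model cobordisms gives a map from $E$ to the space of functors $\N\to\LL$. Composing with $\XX$ gives a map
\[E\longrightarrow\Fun(\N,\Spb)^\simeq.\]
The category $\Spb$ is fibered over $BG$ with fiber $\Spg$, and $\N$ is weakly contractible. So the target is $(\Fun(\N,\Spg)^\simeq)_{hG}$. Taking the colimit is $G$-equivariant, and so we obtain a map $E\to\Spb^{\,\simeq}$.

To identify its values, consider one twisted band. Near the new crossing it is a single disk whose boundary is an unknot. By Lemma \ref{rigid}, its chain map generates an infinite cyclic group of homotopy classes. The inclusion of the oriented resolution lies in this group, and it is not divisible, since it is the identity onto one term of a minimal two-term complex. The two maps therefore agree up to sign. So the maps in our sequence agree on homology with those of \cite{Wil}. By Whitehead's theorem they are equivalences in the same ranges, and the colimit is the colored homotopy type.
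\end{proof}

\appendix
\section{Proof of Lemma \ref{time}}

The argument is a variant of Segal's unravelling construction \cite{Seg}. For a simplicial space $K$, form the semi-simplicial space whose space of $p$-simplices is
\[K_p\times\{t_0<\dots<t_p\},\]
where the set of times is discrete. Let $K^\sharp$ be obtained from it by freely adding degeneracies. There is a natural map $K^\sharp\to K$.

A simplex of $\LL_C^\delta$ with repeated times is uniquely a degeneracy of one with distinct times. For distinct times, $\Psi(t_\bullet,C)$ is equivalent to the space of $p$-simplices of $\LL_C$. So $\LL_C^\delta\simeq\LL_C^\sharp$ over $\LL_C$, and it suffices to prove the following claim. For every $K$, the map $K^\sharp\to K$ is the localization at the edges lying over degenerate edges.

The functor $K\mapsto K^\sharp$ preserves homotopy colimits, and a homotopy colimit of localizations is a localization. We may therefore assume that $K=\Delta^n$. Then $K^\sharp$ is the nerve of the poset $Q=\{0,\dots,n\}\times\R$, in which $(i,t)<(i',t')$ exactly when $i\leq i'$ and $t<t'$. Define functors
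\[\rho(i,t)=i,\qquad\iota(i)=(i,i),\qquad h(i,t)=(i,\,e^t+n).\]
Then $\rho\iota$ is the identity of $[n]$, and there are natural transformations
\[\mathrm{id}_Q\Longrightarrow h\Longleftarrow\iota\rho\]
whose components all lie over identities. The functors $h$ and $\iota\rho$ preserve the class of edges lying over identities. Hence $\rho$ becomes an equivalence once those edges are inverted. \qed

\end{document}
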